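\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{cor-thm}{Corollary}[theorem]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem*{keylemma}{Key Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\End}{\mathrm{End}^1(M)}
\newcommand{\Cr}{\mathrm{Cr}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title[Volume expansion for robustly transitive endomorphisms]{Volume expansion for robustly transitive endomorphisms in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $C^1$ robustly transitive endomorphism of a closed manifold uniformly expands volume along the last bundle of its finest dominated splitting. Critical points are allowed. This extends the partial hyperbolicity theorem of Lizana and Ranter from surfaces to all dimensions, and confirms a conjecture of Lizana, Potrie, Pujals and Ranter. The main tool is a $C^1$ connecting lemma for non-invertible maps, valid for all local diffeomorphisms and for generic maps with critical points.
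\end{abstract}

\maketitle

\section{Introduction and Statement of the Main Results}

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge1$. An \emph{endomorphism} is an element of $\End$, the space of $C^1$ self-maps of $M$ with the $C^1$ topology. We write $\Cr(f)$ for the set of \emph{critical points} of $f$, where $Df$ is not invertible. The map $f$ is \emph{transitive} if some forward orbit is dense, and \emph{robustly transitive} if all maps close to $f$ are transitive.

Our purpose is to determine how much expansion is forced by robust transitivity.

\begin{theorem}\label{A}
Every robustly transitive endomorphism, with or without critical points, uniformly expands volume along its extremal bundle.
\end{theorem}

Let us explain the terms. Let $M_f$ be the space of full orbits $\hat x=(x_i)_{i\in\mathbb Z}$ of $f$, with the shift $\hat f$. A \emph{dominated splitting} is a continuous splitting $T_{x_0}M=E(\hat x)\oplus F(\hat x)$ over $M_f$, with $F\neq0$, satisfying:
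\begin{itemize}
\item \emph{Invariance:} $Df$ maps $E(\hat x)$ into $E(\hat f\hat x)$, and maps $F(\hat x)$ isomorphically onto $F(\hat f\hat x)$;
\item \emph{Domination:} there is $\ell\ge1$ such that $\|Df^\ell|_{E(\hat x)}\|\le\frac12 m(Df^\ell|_{F(\hat x)})$ for all $\hat x$, where $m$ denotes the minimal expansion.
\end{itemize}
We allow the trivial splitting $E=0$ when $f$ has no critical points. A robustly transitive map with critical points has a dominated splitting with $E\ne0$, by \cite[Theorem A and \S2]{LPPR}. The \emph{extremal bundle} is the bundle $F$ of a dominated splitting for which $\dim F$ is minimal, that is, the last bundle of the finest dominated splitting. Theorem \ref{A} says that for some $n\geq 1$,
\[
|\det(Df^n|_{F(\hat x)})|\ge 2\quad\text{for every }\hat x\in M_f.
\]

Since $\ker Df^n\subseteq E$, the dimension of $F$ is at most the rank of $Df^n_x$, for any $x$ and $n$. Two consequences follow at once.

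\begin{cor-thm}\label{A1}
If $f$ is robustly transitive and $Df^n_x$ has rank one for some $x$ and $n$, then $f$ is partially hyperbolic: it has a dominated splitting in which $F$ is a uniformly expanded line bundle.
\end{cor-thm}

\begin{cor-thm}
A robustly transitive endomorphism of a three-manifold with critical points has a dominated splitting in which $F$ is either a uniformly expanded line bundle or a plane bundle whose area is uniformly expanded.
\end{cor-thm}

We now review earlier work. For diffeomorphisms, Theorem \ref{A} is due to Ma\~n\'e \cite{Ma} on surfaces, to D\'iaz, Pujals and Ures \cite{DPU} in dimension three, and to Bonatti, D\'iaz and Pujals \cite{BDP} in general. Lizana and Pujals \cite{LP} adapted \cite{BDP} to local diffeomorphisms that robustly have no nontrivial dominated splitting, and stated in a remark the analogous fact for extremal bundles. For maps with critical points, Lizana and Ranter \cite{LR} proved partial hyperbolicity on surfaces, which is the case $d=2$ of Corollary \ref{A1}. In higher dimension, Lizana, Potrie, Pujals and Ranter \cite{LPPR} obtained a dominated splitting, with no expansion, and conjectured in their introduction that the extremal bundle is volume expanding. Theorem \ref{A} proves that conjecture. Of the results just listed, the proof uses only the existence of the splitting.

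The argument of \cite{BDP} depends on Hayashi's connecting lemma \cite{Ha} and on Ma\~n\'e's ergodic closing lemma \cite{Ma}. Whether endomorphisms satisfy a connecting lemma was asked by Crovisier \cite[Question 2.12]{Cr}, and we know of no earlier answer, even for local diffeomorphisms. Our second result provides one. Put
\[
X_n(f)=\bigcup_{j=1}^n f^j(\Cr(f)).
\]
We say that $f$ has \emph{thin critical values} if, for every $n$, the set $X_n(f)$ contains no forward orbit. Local diffeomorphisms have this property, and so does a residual subset of $\End$ (Lemma \ref{thin}).

\begin{theorem}[Connecting lemma]\label{B}
Let $f$ have thin critical values and let $\U$ be a neighborhood of $f$. There is $N\ge1$ with the following property. Let $z\notin X_N(f)$ satisfy $f^j(z)\ne z$ for $1\le j\le N$, let $U$ be a neighborhood of $z$, and put $\widehat U=\bigcup_{j=0}^Nf^{-j}(U)$. Then $z$ has a neighborhood $U'\subseteq U$ such that, whenever
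\[
x,y\notin\widehat U,\qquad f^m(x)\in U',\qquad y\in f^{m'}(U'),
\]
there are $g\in\U$ and $0<i<n\le m+m'$ with $g=f$ outside $\widehat U$, $g^i(x)\in U$ and $g^n(x)=y$.
\end{theorem}

The map in Theorem \ref{A} need not be generic, and its invariant measures may disappear under perturbation. We therefore also need a closing lemma with no assumption on the critical set.

\begin{theorem}[Closing lemma for measures]\label{C}
Let $f\in\End$ be surjective, with a dominated splitting $E\oplus F$. Let $\mu$ be an ergodic measure whose lift $\hat\mu$ to $M_f$ satisfies $\int\log|\det (Df|_F)|\,d\hat\mu\le0$. Then there are maps $g_n\to f$ with periodic orbits whose invariant probability measures converge to $\mu$.
\end{theorem}

Let us compare these tools with their predecessors.

\smallskip
$\bullet$ Spreading a jump along many iterates goes back to Pugh \cite{Pu}, and doing so along the tree of pre-images of a point is due to Wen \cite{We}. The ergodic closing lemma for local diffeomorphisms is in \cite{Mo,Ca}. Rovella and Sambarino \cite{RS} proved the closing lemma for generic maps with critical points, and Lemma \ref{thin} follows their transversality idea.

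\smallskip
$\bullet$ Taking shortcuts in a pseudo-orbit is Hayashi's idea. In its later forms \cite{WX,BC}, the shortcuts are organized by boxes or tiles whose shape is adapted to the derivative along one orbit. For a non-invertible map, different pre-orbits ask for different shapes. We use no tiles. We give an energy to each pseudo-orbit, and show that a shortest pseudo-orbit of small energy has almost isolated jumps. This argument, and the choice of norms on the tree that makes it work, are the main new ingredients.

\subsection{Sketch of the proof}
Suppose that $f$ is robustly transitive and does not expand volume along its extremal bundle $F$.
\begin{enumerate}
\item We put norms on a tree of pre-images so that a jump at any node can be replaced by much smaller jumps along any branch through it (Section \ref{trees}).
\item With these norms, the energy argument gives Theorem \ref{B} (Section \ref{connecting}).
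\item Some ergodic measure $\mu$ does not expand volume along $F$. By domination it contracts $E$, so its orbits need to be closed only in the direction $F$, where the derivative is invertible. This gives Theorem \ref{C} (Section \ref{closing}).
\item Theorems \ref{B} and \ref{C} give periodic orbits of nearby maps that approximate $\mu$ and are almost dense in $M$. Along them $F$ has no strong domination. As in \cite{BDP}, a further perturbation creates a sink, which is a contradiction (Section \ref{expansion}).
\end{enumerate}

\section{Preliminaries}

\subsection{The quotient cocycle}\label{quotient}
Let $f$ be surjective, as every transitive map is, with a dominated splitting $E\oplus F$, and put $k=\dim F$. The space $E(\hat x)$ depends only on $x_0$ (see \cite[\S2]{LPPR}), so $E$ is a continuous subbundle of $TM$. Let $\Pi_x$ be the orthogonal projection onto $E(x)^\perp$, and define
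\[
A(x)=\Pi_{f(x)}\circ Df_x|_{E(x)^\perp},\qquad J(x)=|\det A(x)|.
\]
We write $A^j(x)$ for the products of this cocycle. The projection $\Pi$ conjugates $Df|_F$ continuously to $A$. Hence $A$ is invertible and
\[
\int\log J\,d\mu=\int\log|\det(Df|_F)|\,d\hat\mu
\]
for every invariant $\mu$. By the usual compactness argument, $f$ uniformly expands volume along $F$ if and only if this integral is positive for every ergodic $\mu$.

\subsection{Perturbation tools}
Fix a bump function $\chi$, supported in the open unit ball of a Euclidean space, equal to $1$ on the ball of radius $1/2$, and with $\|D\chi\|\le3$. The \emph{elementary perturbation}
\begin{equation}\label{bump}
x\mapsto x+\chi\big((x-a)/r\big)\,w
\end{equation}
is supported in $B(a,r)$, and its derivative is within $3|w|/r$ of the identity.

We use two known results.

\smallskip
\noindent\textbf{Franks' Lemma} \cite{Fr}, \cite[\S1]{LPPR}. \emph{Given a neighborhood $\U$ of $f$, there is $\eps>0$ such that the following holds for every $g$ close enough to $f$. Any $\eps$-perturbation of $Dg$ over a finite set is the derivative of a map in $\U$ which agrees with $g$ on that set and outside an arbitrarily small neighborhood of it.}

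\smallskip
\noindent\textbf{Theorem of Bonatti, Gourmelon and Vivier} \cite[Corollary 2.18]{BGV}. \emph{Given $k$, $K$ and $\eps>0$, there are $\ell'$ and $n_0$ with the following property. Consider a $k$-dimensional linear cocycle over a periodic orbit of period greater than $n_0$, bounded by $K$ together with its inverse. Either it has a nontrivial dominated splitting with $\ell=\ell'$, or it has an $\eps$-perturbation whose eigenvalues at the period all have the same modulus.}

\subsection{Thin critical values}

\begin{lemma}\label{thin}
\begin{enumerate}
\item[(a)] Let $f$ have thin critical values. Then $X_n(f)$ contains no periodic point. Moreover, there are $T_n\ge1$ and a compact set $Y_n\subseteq M\setminus X_n(f)$ such that any $T_n$ consecutive points of an orbit include a point of $Y_n$.
\item[(b)] The maps with thin critical values form a residual subset of $\End$.
\end{enumerate}
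\end{lemma}

\begin{proof}
If a point of period $\pi$ lies in $X_n(f)$, its orbit lies in $X_{n+\pi}(f)$. Next, if $X_n(f)$ contains no forward orbit, the open sets $\{x: d(f^j(x),X_n(f))>1/i\}$ cover $M$. A finite subcover gives $T_n$ and $Y_n$, and proves (a). Since $X_n(g)$ is upper semicontinuous in $g$, the same subcover shows that the condition for a given $n$ is open.

It remains to prove density. Consider $s$ distinct points of $M$, and impose two kinds of conditions: $s'$ of the points are mapped to prescribed members of the collection, and $c$ of them are critical with prescribed coranks. This defines a submanifold of codimension at least $ds'+c$ in the space of $s$-fold $1$-jets. By the multijet transversality theorem \cite[Theorem II.4.13]{GG}, a generic $C^\infty$ map $f$ has no such collection with $ds'+c>ds$.

Suppose that an orbit $(y_i)_{i\ge0}$ of such an $f$ lies in $X_n(f)$. If it is finite, some critical point has a finite orbit. This orbit is a collection with $s'=s$ and $c=1$, which is excluded. If it is infinite, write $y_{in}=f^{k_i}(c_i)$ for $0\le i\le d$, with $c_i$ critical and $1\le k_i\le n$. The $c_i$ are distinct, because $c_i=c_j$ gives $in+k_j=jn+k_i$. The orbit segments from the $c_i$ to $y_{dn}$ form a collection with $s'=s-1$ and $c=d+1$, which is also excluded.
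\end{proof}

\section{Norms on a tree}\label{trees}

A \emph{tree of depth $N$} is a finite tree with a root $o$, all of whose leaves have depth $N$. We write $\nu\preceq\nu'$ if $\nu$ lies on the path from $o$ to $\nu'$. A \emph{branch} is the path from $o$ to a leaf. Suppose that each node $\nu$ carries a positive definite quadratic form $S_\nu$ on a fixed vector space.

A node $\nu$ is \emph{$(n,K)$-tame} if $K^{-1}S_\nu\le S_{\nu'}\le KS_\nu$ for every $\nu'\succeq\nu$ at most $n$ levels deeper. Given sequences $(K_n)_{n\geq0}$ and $(T_n)_{n\geq0}$, the tree is \emph{controlled} if, for every $n$, any $T_n$ consecutive nodes of a branch include an $(n,K_n)$-tame node. This property survives when we restrict the forms to a subspace, or keep only the descendants of a node down to a given depth.

\begin{lemma}\label{weights}
Fix $k\ge0$, $\eps\in(0,1)$, $(K_n)$ and $(T_n)$. There is $N$ such that every controlled tree of depth $N$, with forms on a $k$-dimensional space, has weights $\tau_\nu\ge0$ with $\tau_o=1$ and
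\begin{equation}\label{leverage}
\tau_\nu S_\nu\le\eps\sum_{\nu'\preceq\beta}\tau_{\nu'}S_{\nu'}\qquad\text{for every leaf $\beta$ and every }\nu\preceq\beta.
\end{equation}
If the root is $(N,K)$-tame, the weights are bounded in terms of $K$ and the fixed data.
\end{lemma}

\begin{proof}
We use induction on $k$. For $k=0$ take $N=0$. Let $n$ be the depth given by the lemma for $k-1$ and $\eps/4$, and let $C$ be the corresponding bound on the weights for $K=K_n$. Put $\theta=\eps/(3(n+1)CK_n)$.

We first describe a \emph{round}. It starts at an $(n,K_n)$-tame node $\nu\ne o$ whose strict ancestors already have weights. Let $G$ be the sum of the weighted forms of these ancestors. Let $q$ be the maximum of $G/S_\nu$, attained at a vector $e$, and let $V_0$ be the $G$-orthogonal complement of $e$. Apply the induction hypothesis to the subtree of depth $n$ rooted at $\nu$, with the forms restricted to $V_0$. Multiply the resulting weights by $\theta q$.

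Let $H_0,\dots,H_n$ be the weighted forms, on the whole space, along a branch of this subtree, and let $H$ be their sum. Then
\[
H_0=\theta qS_\nu\ge\theta G,\qquad H(e)\le(n+1)CK_n\theta qS_\nu(e)=\tfrac\eps3G(e).
\]
Write any vector as $\xi=\xi_0+\xi_1$, with $\xi_0\in V_0$ and $\xi_1\in\R e$. Since $G(\xi_1)\le G(\xi)$,
\begin{align*}
H_i(\xi)&\le2H_i(\xi_0)+2H_i(\xi_1)\le\tfrac\eps2H(\xi_0)+2H(\xi_1)\\
&\le\eps H(\xi)+3H(\xi_1)\le\eps(H+G)(\xi).
\end{align*}
Thus the nodes of the round satisfy \eqref{leverage}, and the round multiplies $G$ by at least $1+\theta$.

Choose $r$ with $(1+\theta)^r\ge1/\eps$ and put $N=r(T_n+n)$. Give the root weight $1$. Along each branch perform $r$ rounds, each starting at the first $(n,K_n)$-tame node not yet used. All other nodes get weight $0$. The rule at a node does not depend on the branch through it, so the weights are well defined. After $r$ rounds the sum is at least $S_o/\eps$, so the root satisfies \eqref{leverage} too.

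Finally, let the root be $(N,K)$-tame. If $G\le bS_o$ at the start of a round, its weights are at most $\theta bKC$, and at its end the sum is at most $b(1+(n+1)\theta CK^2)S_o$. There are $r$ rounds, which gives the bound.
\end{proof}

\begin{cor}\label{norms}
Fix $k\geq1$, $\gamma\in(0,1)$, $(K_n)$ and $(T_n)$. There is $N$ with the following property. For every controlled tree of depth $N$ with forms on $(\R^k)^*$, there are weights $\tau_\nu>0$ and norms $\|\cdot\|_\nu$ on $\R^k$ such that, denoting by $|\cdot|_\nu$ the Euclidean norm dual to $\tau_\nu S_\nu$:
\begin{itemize}
\item[(N1)] $\|v\|_{\nu'}\le\|v\|_\nu\le\gamma|v|_\nu$ whenever $\nu\preceq\nu'$;
\item[(N2)] $\big\|\sum_{\nu'\preceq\nu}v_{\nu'}\big\|_\nu^2\le\sum_{\nu'\preceq\nu}|v_{\nu'}|_{\nu'}^2$ for any vectors $v_{\nu'}$;
\item[(N3)] for every leaf $\beta$, every $v$ is a sum $\sum_{\nu\preceq\beta}v_\nu$ with $\sum|v_\nu|_\nu^2=\|v\|_\beta^2$ and $|v_\nu|_\nu\le\gamma\|v\|_\beta$.
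\end{itemize}
\end{cor}

\begin{proof}
Apply Lemma \ref{weights} with $\eps=\gamma^2$. Replace the zero weights by positive ones so small that \eqref{leverage} still holds. Regard $Q_\nu=\tau_\nu S_\nu$ and $G_\beta=\sum_{\nu\preceq\beta}Q_\nu$ as symmetric matrices, and put
\[
\|v\|_\nu^2=\max\{\langle G_\beta^{-1}v,v\rangle:\beta\succeq\nu\text{ a leaf}\}.
\]
Then (N1) follows from $Q_\nu\le\gamma^2G_\beta$, and (N2) from the Cauchy--Schwarz inequality. For (N3) take $v_\nu=Q_\nu G_\beta^{-1}v$.
\end{proof}

\section{The connecting lemma}\label{connecting}

We first state a lemma in a linear model and deduce Theorem \ref{B} from it. Fix $L\ge100$ and put
\[
\Lambda=L^7,\qquad\delta=10^{-4}/\Lambda,\qquad\gamma=\delta^6/\Lambda.
\]
Consider a tree with norms on $\R^d$ satisfying (N1)--(N3), and an open ball $B\subseteq\R^d$.

A \emph{step} $s$ consists of a node $\nu(s)$, an \emph{in-point} $a(s)$ and an \emph{out-point} $b(s)$. Its \emph{jump} is $w(s)=b(s)-a(s)$, and $|w(s)|$ means $|w(s)|_{\nu(s)}$. A \emph{passage} has one step at each node of a branch, ordered from the leaf to the root, with each out-point equal to the next in-point. Its \emph{entry} is its leaf together with its first in-point. Its \emph{exit} is its last out-point. A \emph{chain} is a finite ordered list of passages. A \emph{splice} replaces two or more consecutive passages $P,\dots,P'$ by a single passage having the entry of $P$ and the exit of $P'$.

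\begin{keylemma}
The center of $B$ has a neighborhood $B'\subseteq B$ with the following property. Take a chain in $B$ whose jumps all vanish, except possibly for one step whose in-point and out-point lie in $B'$. Finitely many splices turn it into a chain in $B$ for which there are compactly supported diffeomorphisms $h_\nu$ of $B$ such that:
\begin{itemize}
\item $h_{\nu(s)}(a(s))=b(s)$ for every step $s$;
\item $Dh_\nu$ is within $18/L$ of the identity for the norm $|\cdot|_\nu$.
\end{itemize}
\end{keylemma}

\subsection{Proof of Theorem \ref{B}}
Choose $\eps>0$ so that $f\circ h\in\U$ whenever $h$ is $\eps$-close to the identity in the $C^1$ topology. Choose $L$ large, depending only on $\eps$ and $M$. Let $T_n$ and $Y_n$ be given by Lemma \ref{thin}, and let $K_n$ bound $\|(Df^i_x)^{\pm1}\|^2$ for $i\le n$ and $x\in f^{-i}(Y_n)$. Let $N$ be given by Corollary \ref{norms}.

Take $z$ and $U$ as in the statement. If $f^{-N}(z)$ is empty, the hypotheses on $x$ cannot hold for small $U'$. Otherwise it is a finite set, and its images under $f^{N-j}$, $0\le j\le N$, are the nodes of depth $j$ of a tree with root $z$. Fix a chart $\varphi$ centered at $z$. For $\nu$ of depth $j$, put
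\[
S_\nu(\xi)=|D(\varphi\circ f^j)_\nu^*\,\xi|^2.
\]
The nodes lying in $Y_n$ are $(n,K_n)$-tame, so the tree is controlled and Corollary \ref{norms} applies. The derivative $D(\varphi\circ f^j)_\nu$ is a similarity from $T_\nu M$ to $(\R^d,|\cdot|_\nu)$.

Let $B$ be a small ball centered at $\varphi(z)$, with $W=\varphi^{-1}(B)\subseteq U$. We may assume that $W,f^{-1}(W),\dots,f^{-N}(W)$ are pairwise disjoint. We may also assume that the nodes have disjoint neighborhoods $W_\nu$, each mapped diffeomorphically onto $B$ by $\varphi\circ f^j$, and that those of the leaves cover $f^{-N}(W)$. In these charts, the map $f:W_\nu\to W_{f(\nu)}$ is the identity for $\nu\ne z$. Put $U'=\varphi^{-1}(B')$.

Follow the orbit of $x$ up to $f^m(x)\in U'$, jump to a point of $U'\cap f^{-m'}(y)$, and follow its orbit up to $y$. Since $x,y\notin\widehat U$, the visits of this pseudo-orbit to $\bigcup W_\nu$ form complete passages, hence a chain as in the Key Lemma. A splice yields a shorter pseudo-orbit from $x$ to $y$, which still visits $W$ and jumps only inside $\bigcup W_\nu$.

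Let $h$ be given by $h_\nu$ in the chart of $W_\nu$, and by the identity elsewhere. If $B$ is small enough, the derivatives of the charts are almost similarities, so $h$ is $\eps$-close to the identity. The final pseudo-orbit gives an orbit of $g=f\circ h$ with the required properties. \qed

\subsection{Admissible chains}
We turn to the Key Lemma. Give each step $s$ an \emph{anchor} $c(s)\in B$, and each passage $P$ a \emph{budget} $R(P)\ge0$. We write $R(s)$ for the budget of the passage containing $s$. Put
\[
\sigma(s)=\operatorname{dist}(c(s),\partial B),\qquad\omega(s)=|w(s)|/\sigma(s),
\]
where the distance is the standard one. Let $Z(s)$ be the set of steps $t$ at the node $\nu=\nu(s)$ such that
\[
R(t)\le\delta^3\omega(s)\quad\text{and}\quad\|c(t)-a(s)\|_\nu\le3\delta^3|w(s)|.
\]
We call $s$ \emph{crowded} if $Z(s)$ has at least two elements. The \emph{energy} of the chain is
\[
\Phi=\sum_PR(P)^2+\delta^5\sum_{s\text{ crowded}}\omega(s)^2.
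\]
The second sum is a reserve, which will pay for removing the crowds. The chain is \emph{admissible} if $\Phi\le\Phi_0$ and
\begin{itemize}
\item[(I1)] $\sum_{s\in P}\omega(s)^2\le R(P)^2$ for every passage $P$;
\item[(I2)] $\|a(s)-c(s)\|_{\nu(s)}\le\sigma(s)R(s)$ for every step $s$.
\end{itemize}

The constant $\Phi_0>0$ is chosen as follows. In an admissible chain, $a(s)$ and $b(s)$ lie within $C\sqrt{\Phi_0}\,\sigma(s)$ of $c(s)$, where $C$ depends only on the norms. Also, $\sigma$ is a $1$-Lipschitz function of the anchor, and consecutive steps of a passage share a point. Hence, for $\Phi_0$ small enough, every step $s$ of an admissible chain satisfies:
\begin{itemize}
\item[(I3)] the ball $\{x:|x-a(s)|_{\nu(s)}\le\Lambda|w(s)|\}$ is contained in $B$. If a step $t$ at $\nu(s)$ has its in-point in this ball or belongs to $Z(s)$, then $\sigma(s)/2\le\sigma\le2\sigma(s)$ on the whole passage of $t$.
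\end{itemize}

For the initial chain, take $c(s)=a(s)$. Give budget $\omega(s)$ to the passage of the exceptional step $s$, and budget $0$ to the others. This chain is admissible if $B'$ is small enough.

We use two kinds of splices. In both, $t\in P$ and $t'\in P'$ are steps at the same node $\nu$, the passage $P$ comes before $P'$, and the passages between them are deleted. Surviving steps keep their anchors. Put $\bar R=(R(P)^2+R(P')^2)^{1/2}$.

\smallskip
\noindent\textbf{Rough splice.} Keep the steps of $P$ up to and including $t$, and the steps of $P'$ after $t'$. Change the out-point of $t$ to $b(t')$. If $\omega^*$ is the new value of $\omega(t)$, give the new passage the budget
\[
R^*=(\bar R^2+\omega^{*2})^{1/2}.
\]
Conditions (I1) and (I2) are preserved. No in-point moves, and only one jump changes.

\smallskip
\noindent\textbf{Smooth splice.} Keep the steps of $P$ before $t$, and the steps of $P'$ from $t'$ on. Let $\beta$ be the leaf of $P$, and decompose $v=a(t')-a(t)$ as $\sum_{\nu'\preceq\beta}v_{\nu'}$ according to (N3). Add $v_{\nu'}$ to the jump at each node $\nu'$, keeping the entry of $P$. The exit is then that of $P'$. If $\sigma_*$ is the minimum of $\sigma$ on $P\cup P'$, give the new passage the budget
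\[
R^*=\bar R+2\|v\|_\nu/\sigma_*.
\]
Condition (I1) follows from Minkowski's inequality, as $\sum|v_{\nu'}|^2_{\nu'}=\|v\|_\beta^2\le\|v\|_\nu^2$. The in-point at $\nu'$ moves by
\[
v-\sum_{\nu''\preceq\nu'}v_{\nu''}\quad\text{if }\nu'\succ\nu,\qquad\qquad-\sum_{\nu''\preceq\nu'}v_{\nu''}\quad\text{if }\nu'\preceq\nu.
\]
By (N1) and (N2), this vector has $\|\cdot\|_{\nu'}$-norm at most $2\|v\|_\nu$. So (I2) is preserved.

\smallskip
Under both splices, anchors do not move, no step is created, and the budget of a surviving step does not decrease. Therefore:
\begin{itemize}
\item[$(\ast)$] if a surviving step $s$ keeps its in-point and its jump, then $Z(s)$ can only shrink. In particular, $s$ cannot become crowded.
\end{itemize}
By (I1), the passage produced by a smooth splice contributes at most $(1+\delta^5)R^{*2}$ to $\Phi$.

\subsection{Proof of the Key Lemma}
Among the admissible chains obtained from the initial one by these splices, choose one with the fewest passages. Then no rough or smooth splice can be performed on it without increasing $\Phi$. In the two claims below, $s$ is a step with nonzero jump, and we write $\nu=\nu(s)$, $\omega=\omega(s)$ and $|w|=|w(s)|$.

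\medskip
\noindent\textbf{Claim 1.} \emph{The step $s$ is not crowded.}

\begin{proof}
Otherwise, perform the smooth splice of the first and last elements $t,t'$ of $Z(s)$. Neither is in the passage of $s$, because $R(s)\ge\omega$. By (I2) and (I3), the in-points of $t$ and $t'$ are within $2\delta^3|w|$ of their anchors for $\|\cdot\|_\nu$. Hence $\|v\|_\nu\le10\delta^3|w|$, and
\[
R^*\le\sqrt2\,\delta^3\omega+40\delta^3\omega\le42\delta^3\omega.
\]
After the splice, either $s$ has been deleted or $Z(s)\subseteq\{t'\}$. By $(\ast)$, the energy changes by at most $2(42\delta^3\omega)^2-\delta^5\omega^2<0$, a contradiction.
\end{proof}

Call $s$ \emph{dominant} if every step $t$ at $\nu$ with $|a(t)-a(s)|_\nu\le\Lambda|w|$ satisfies $|w(t)|\le2\Lambda|w|$.

\medskip
\noindent\textbf{Claim 2.} \emph{If $s$ is dominant, at most seven steps $t$ at $\nu$ satisfy $|a(t)-a(s)|_\nu\le\Lambda|w|$.}

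\begin{proof}
We sort these steps by their budgets.

\emph{Small budgets: $R(t)\le\delta^3\omega$.} By (N1), (I2) and (I3),
\[
\|c(t)-a(s)\|_\nu\le2\delta^3|w|+\gamma\Lambda|w|\le3\delta^3|w|.
\]
So $t\in Z(s)$, and by Claim 1 there is at most one such step.

\emph{Intermediate budgets: $r<R(t)\le r/\delta^2$, where $r=\delta^3\omega$ or $r=\delta\omega$.} Suppose that one of these two classes has three steps, and perform the smooth splice of the first and the last. It deletes the middle passage, whose budget exceeds $r$. We have $\|v\|_\nu\le2\gamma\Lambda|w|$, so $R^*=\bar R+e$ with
\[
\bar R\le\sqrt2\,r/\delta^2,\qquad e\le8\delta^6\omega\le8\delta^3r.
\]
The energy changes by at most
\[
2\bar Re+e^2+\delta^5(\bar R+e)^2-r^2\le(23\delta+64\delta^6+4\delta-1)r^2<0.
\]
Thus each of the two classes has at most two steps.

\emph{Large budgets: $R(t)>\omega/\delta$.} Suppose that there are three such steps, and perform the rough splice of the first and the last. As $s$ is dominant, the new jump has norm at most $4\Lambda|w|$, so $\omega^*\le8\Lambda\omega$. By $(\ast)$, only the modified step can add to the reserve. The middle passage is deleted, so the energy changes by at most $2(8\Lambda\omega)^2-\omega^2/\delta^2<0$. Thus there are at most two such steps.
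\end{proof}

It remains to isolate the jumps completely. Anchors and budgets play no further role. At each node $\nu$ we measure distances with $|\cdot|_\nu$ and consider only the steps at $\nu$.

Let $s$ be dominant. By Claim 2, one of the seven annuli
\[
\{x:L^i|w(s)|<|x-a(s)|_\nu\le L^{i+1}|w(s)|\},\qquad0\le i\le6,
\]
contains no in-point. Let $\rho(s)$ be its inner radius, and let $D(s)$ be the closed ball with center $a(s)$ and radius $\rho(s)$. If a step $t$ with nonzero jump is not dominant, the ball $\bar B(a(t),|w(t)|)$ is contained in the corresponding ball of a step with a larger jump. Repeating this, we find that it is contained in some $D(s)$.

Go through the dominant steps in order of decreasing $\rho(s)$, and \emph{select} $D(s)$ if its center lies in no previously selected ball. The annuli are empty, so the centers of two selected balls are more than $L$ times the larger radius apart. Hence the dilated balls $\frac L2D$, with $D$ selected, are pairwise disjoint. They lie in $B$ by (I3). Every $D(s)$ is contained in $2D$ for some selected $D$, and every in-point in $LD$ lies in $D$. Consequently:
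\begin{itemize}
\item[$(\ast\ast)$] every step with nonzero jump has its in-point in a selected ball $D$ and its out-point in $2D$.
\end{itemize}

Keep the selected balls fixed. As long as two steps at some node have their in-points in the same selected ball, perform their rough splice. This preserves $(\ast\ast)$ and creates no in-point. When the process ends, each ball $\frac L2D$ contains the in-point of at most one step $t$. That in-point lies in $D$, and $|w(t)|\le3\rho$, where $\rho$ is the radius of $D$. On $\frac L2D$, define $h_\nu$ by \eqref{bump} with $r=L\rho/2$ and $w=w(t)$. Let $h_\nu$ be the identity everywhere else. These maps have the required properties. \qed

\section{Closing invariant measures}\label{closing}

In this section we prove Theorem \ref{C}, with the notation of \S\ref{quotient}. We may assume that $\mu$ is not periodic, so that it gives measure zero to the periodic points.

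\subsection{Contraction along $E$}
Put $\lambda(\hat x)=\frac34m(Df^\ell|_{F(\hat x)})$ and $\lambda_n(\hat x)=\prod_{i<n}\lambda(\hat f^{i\ell}\hat x)$. We have $\lambda_n\le(3/4)^n|\det(Df^{n\ell}|_F)|^{1/k}$. By Birkhoff's theorem, for $\hat\mu$-almost every $\hat x$ there is $C_0$ such that
\begin{equation}\label{decay}
\lambda_n(\hat x)\le C_0(4/5)^n\quad\text{for all }n\ge0.
\end{equation}
The next lemma is a form of the stable manifold theorem under domination (compare \cite{ABC}). We include the usual Lyapunov--Perron proof, since $f$ may have critical points.

\begin{lemma}\label{stable}
If $\hat x$ satisfies \eqref{decay} and $e\in E(x_0)$ is small, there is a point $x'=\exp_{x_0}(e+o(|e|))$ such that $d(f^i(x'),x_i)\le C(4/5)^{i/\ell}|e|$ for all $i\ge0$. The estimates depend only on $f$ and $C_0$.
\end{lemma}

\begin{proof}
In exponential charts at $x_{n\ell}$ and $x_{(n+1)\ell}$, write $f^\ell=D_n+\phi_n$, where $D_n$ is the derivative at $0$. The Lipschitz constant of $\phi_n$ on the ball of radius $r$ tends to zero with $r$, uniformly in $n$. A sequence $u_n=u_n^E+u_n^F$ is an orbit if it solves
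\begin{align*}
u_n^E&=D_{n-1}\cdots D_0e+\sum_{i<n}D_{n-1}\cdots D_{i+1}\phi_i(u_i)^E,\\
u_n^F&=-\sum_{i\ge n}(D_i\cdots D_n|_F)^{-1}\phi_i(u_i)^F.
\end{align*}
The linear maps in the two sums have norms at most $(2/3)^{n-i-1}\lambda_n/\lambda_{i+1}$ and $(3/4)^{i-n+1}\lambda_n/\lambda_{i+1}$ respectively. Also, $\lambda$ is bounded below and $\lambda_n\le C_0$. So for small $e$ the right-hand side is a contraction of the ball $\sup_n|u_n|/\lambda_n\le2|e|$, with Lipschitz constant $o(1)$. Take $x'=\exp_{x_0}(u_0)$, where $(u_n)$ is the fixed point.
\end{proof}

\subsection{Choice of an orbit segment}
Fix a neighborhood $\U$ of $f$. Choose $L\geq1$ such that $h\circ f\in\U$ whenever $h$ is made of elementary perturbations \eqref{bump} with $|w|\le r/L$, in exponential charts and with small disjoint supports. Put $\gamma=(200L)^{-1/2}$. Let $\Gamma$ bound $\|A^{\pm1}\|$, and let $N$ be given by Corollary \ref{norms} for $K_n=2\Gamma^{2n}$ and $T_n=1$.

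Take a closed coordinate ball $W_0$ around a point of the support of $\mu$, in which coordinate lengths do not exceed Riemannian ones. Over $W_0$, identify $E^\perp$ isometrically with $\R^k$. Differences of points of $W_0$ are taken in these coordinates. For $x\in f^{-j}(W_0)$, put $S_j(x)(\xi)=|A^j(x)^*\xi|^2$.

Choose a finite Borel partition of $M$ whose atoms have $\mu$-null boundaries. Take it so fine that some atom $W\subseteq W_0$ has positive measure, and that $S_j(x)\le2S_j(x')$ whenever $j\le N$ and $x,x'\in f^{-j}(W_0)$ lie in the same atom. The itineraries of the segments $x,f(x),\dots,f^j(x)$ with $f^j(x)\in W$ and $j\leq N$ are the nodes of a tree of depth $N$, with root $W$. For each node $\nu$ choose one such $x$ and put $S_\nu=S_j(x)$. This tree is controlled, so Corollary \ref{norms} gives weights and norms. Put
\[
C_1=(2N+5L)\max(1,\|Df\|)^N\max_\nu\sqrt{\tau_\nu},\qquad\kappa=1/(20C_1).
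\]

Let $(x_i)_{i\in\mathbb Z}$ be a $\hat\mu$-typical orbit. If $x_b\in W$, the segment $x_{b-N},\dots,x_b$ defines a leaf $\beta(b)$. For $a<b$ with $x_a,x_b\in W$, define
\[
D(a,b)=\|\Pi_{x_b}(x_a-x_b)\|_{\beta(b)}+\kappa|x_a-x_b|.
\]
There is $C_2$ such that $D(a,b)\le C_2\rho$ whenever $x_a$ and $x_b$ lie in a coordinate cube of side $\rho$. Put $K=20C_1C_2+2$.

Let $\widehat W\subseteq M_f$ be the set of orbits whose zeroth point is in $W$. By Egorov's theorem and regularity, there is a compact set $\widehat G\subseteq\widehat W$ with
\begin{equation}\label{rare}
(K+1)^d\,\hat\mu(\widehat W\setminus\widehat G)<\hat\mu(\widehat G),
\end{equation}
on which the following hold:
\begin{itemize}
\item[(G1)] the points of index $-N,\dots,0$ lie in the interiors of their atoms;
\item[(G2)] the point of index $0$ is not periodic;
\item[(G3)] inequality \eqref{decay} holds with a fixed $C_0$;
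\item[(G4)] the forward empirical measures converge uniformly to $\mu$.
\end{itemize}
A time $i$ is \emph{good} if $\hat f^i\hat x\in\widehat G$. By (G2) and compactness,
\begin{equation}\label{long}
\text{if $a$ is good, $c>a$ and $d(x_a,x_c)$ is small, then $c-a$ is large.}
\end{equation}

The following counting argument is in the spirit of \cite{Ma}. Take a grid of cubes $q$ of small side $\rho$, and let $q^*$ be the cube concentric with $q$ of side $K\rho$. If $q$ meets the projection of $\widehat G$, then $q^*\subseteq W$ by (G1). We claim that for some $q$ there are good times $a_0<b_0$, with $x_{a_0},x_{b_0}\in q$, such that every visit to $q^*$ between them is good. Otherwise, for each $q$, good visits to $q$ would be no more frequent than visits to $q^*$ that are not good. Each point lies in at most $(K+1)^d$ cubes $q^*$, so summing over $q$ would contradict \eqref{rare}.

Among the pairs of good times $a_0\le a<b\le b_0$ satisfying
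\begin{equation}\label{family}
|x_b-x_{b_0}|+10C_1D(a,b)\le10C_1D(a_0,b_0),
\end{equation}
choose one with $b-a$ minimal. Put $D=D(a,b)$, so that $0<D\le C_2\rho$. From now on, $O(\cdot)$ and $o(\cdot)$ refer to $\rho\to0$, with all previous choices fixed. By \eqref{long}, $b-a\to\infty$.

\subsection{Proof of Theorem \ref{C}}
Put $y=x_b$, $y_j=x_{b-j}$ and $\beta=\beta(b)$. Let $\nu_j$ be the node of depth $j$ on the branch of $\beta$, and write $\tau_j=\tau_{\nu_j}$. Decompose $v=\Pi_y(x_a-y)$ as $\sum_{j=0}^Nv_j$ according to (N3). The vectors $\xi_j=A^j(y_j)^{-1}v_j\in T_{y_j}M$ satisfy $|\xi_j|\le\sqrt{2\tau_j}\,\gamma D$. Define
\[
u_{N+1}=0,\qquad u_j=Df\,u_{j+1}+\xi_j\in T_{y_j}M.
\]
Then $\Pi_yu_0=v$. Hence $\exp_y(u_0)-x_a=e+o(D)$ for some $e\in E(x_a)$ with $|e|=O(D)$. Lemma \ref{stable} gives a point $x'_a$, within $o(D)$ of $\exp_y(u_0)$, whose orbit $x_i'=f^{i-a}(x'_a)$ satisfies
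\begin{equation}\label{shadow}
d(x_i',x_i)=O\big((4/5)^{(i-a)/\ell}D\big).
\end{equation}

Put $z_j=\exp_{y_j}(u_j)$ for $1\le j\le N$ and $z_0=x'_a$. Consider the closed pseudo-orbit
\begin{equation}\label{cycle}
x'_a,\ \dots,\ x'_{b-N-1},\ z_N,\ \dots,\ z_1,\ z_0=x'_a.
\end{equation}
Let $p_j$ be the image under $f$ of the term preceding $z_j$. Then $p_j=\exp_{y_j}(Df\,u_{j+1}+o(D))$, and so $d(p_j,z_j)\le2\sqrt{\tau_j}\,\gamma D$. Let $B_j$ be the ball with center $p_j$ and radius $r_j=2L\sqrt{\tau_j}\,\gamma D$. These balls are pairwise disjoint for small $\rho$, by \eqref{long} applied at the good time $b$.

\medskip
\noindent\textbf{Claim.} \emph{For small $\rho$, no point $x'_i$ with $a<i<b-N$ lies in a ball $B_j$.}

\begin{proof}
Suppose that $x_i'\in B_j$, and put $c=i+j\in(a,b)$. Then $d(x_c,x_a)=O(D)$, so $i-a\to\infty$ by \eqref{long}. By \eqref{shadow}, $d(x_i',x_i)=o(D)$. Therefore
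\[
x_i=\exp_{y_j}(Df\,u_{j+1}+\zeta)\quad\text{with }|\zeta|\le2r_j.
\]
Applying $f^j$ gives $|x_c-y|\le C_1D$. By \eqref{family}, $x_c\in q^*$, so $c$ is good. By (G1) at time $b$, the segments $x_i,\dots,x_c$ and $y_j,\dots,y$ have the same itinerary, so $\nu_j\preceq\beta(c)$.

Put $v^+=\sum_{l>j}v_l$, $v^-=\sum_{l\le j}v_l$ and $\zeta'=\Pi_yDf^j\zeta$. Then
\[
\Pi_y(x_c-y)=v^++\zeta'+o(D),\qquad\Pi_{x_c}(x_a-x_c)=v^--\zeta'+o(D).
\]
We have $|\zeta'|_{\nu_j}\le6L\gamma D$, so $\|\zeta'\|_{\nu_j}\le0.03D$ by (N1). Moreover $\kappa|x_c-y|\le0.05D$. It follows that
\[
D(c,b)\le\|v^+\|_\beta+0.1D,\qquad D(a,c)\le\|v^-\|_{\nu_j}+(D-\|v\|_\beta)+0.1D.
\]
By (N2) and (N3),
\[
\|v^+\|_\beta^2+\|v^-\|_{\nu_j}^2\le\|v\|_\beta^2\le D^2.
\]
If both $D(c,b)$ and $D(a,c)$ exceeded $0.9D$, we would get $\|v\|_\beta\geq\|v^+\|_\beta>0.8D$ and then $\|v^-\|_{\nu_j}>0.6D$. This contradicts the last inequality. So one of them is at most $0.9D$. The corresponding pair satisfies \eqref{family}, against the minimality of $b-a$.
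\end{proof}

Let $h$ be made of the elementary perturbations supported in the $B_j$ that send $p_j$ to $z_j$. By the Claim, \eqref{cycle} is a periodic orbit of $h\circ f\in\U$. It stays within $O(D)$ of the segment $x_a,\dots,x_{b-1}$. By (G4), its measure tends to $\mu$ as $\rho\to0$. This proves Theorem \ref{C}. \qed

\section{Volume expansion}\label{expansion}

We will use that a transitive map has no sink, and that its points with dense forward orbit are dense in $M$.

\subsection{Almost dense periodic orbits}

\begin{prop}\label{spread}
Let $\V$ be an open set of transitive maps. Suppose that some map in $\V$ has a hyperbolic periodic point $p$ whose derivative at the period is invertible and has an eigenvalue of modulus less than one. Let $\mathcal N$ be a neighborhood of the measure on the orbit of $p$, and let $\eps>0$. Then some map in $\V$ has an $\eps$-dense periodic orbit whose measure belongs to $\mathcal N$.
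\end{prop}

\begin{proof}
Since $p$ is not a sink, it is a saddle. Let $\pi$ be its period. Shrink $\V$ so that $p$ has a continuation of the same kind, still denoted $p$, whose measure is in the interior of $\mathcal N$. Its local invariant manifolds, taken as open discs, vary continuously. For a nonempty open set $V\subseteq M$, define:
\begin{itemize}
\item $\mathcal A^u(V)$, the set of $g\in\V$ such that $g^m(W^u_\loc(p))$ meets $V$ for some $m$;
\item $\mathcal A^s(V)$, the set of $g\in\V$ for which there are $x\in V$ and $m$ with $g^m(x)\in W^s_\loc(p)$ and $Dg^m_x$ invertible.
\end{itemize}
Both sets are open. We show that they are dense in $\V$.

Take $g\in\V$ with thin critical values and a neighborhood $\U\subseteq\V$ of $g$. Let $N$ be given by Theorem \ref{B}. By Lemma \ref{thin} and hyperbolicity, that theorem applies to every $z\ne p$ close to $p$. The set $\bigcup_{j\le N}g^{-j}(z)$ is finite and misses the orbit of $p$. So for small $U$, the set $\widehat U$ misses a nonempty open set $V'\subseteq V$ and a neighborhood $\mathcal O$ of the orbit of $p$ that contains no critical point.

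For $\mathcal A^u(V)$, take $z\in W^u_\loc(p)$. Let $x$ be a backward iterate of $z$ in $W^u_\loc(p)$ whose local backward orbit stays in $\mathcal O$. By transitivity, some iterate of $U'$ contains a point $y\in V'$. Theorem \ref{B} connects $x$ to $y$ without changing $g$ on $\mathcal O$. The resulting map is in $\mathcal A^u(V)$.

For $\mathcal A^s(V)$, take $z\in W^s_\loc(p)$. Let $y$ be a forward iterate of $z$ whose forward orbit stays in $\mathcal O$, and let $x\in V'$ have a dense orbit. Connect $x$ to $y$ by Theorem \ref{B}. The finitely many critical points on the connecting segment lie outside $\mathcal O$. By Franks' Lemma, we can make the derivative invertible at these points without changing the orbit of $x$. The resulting map is in $\mathcal A^s(V)$.

By Baire's theorem and Lemma \ref{thin}, some $g\in\V$ with thin critical values belongs to $\mathcal A^u(V)\cap\mathcal A^s(V)$ for every $V$. Since $g$ is transitive, there are a nonempty open set $V$ and a neighborhood $\U\subseteq\V$ of $g$ such that every point of $V$ has an $\eps$-dense orbit under every map in $\U$. Let $N$ be given by Theorem \ref{B}. By Sard's theorem the compact set $X_N(g)$ has measure zero, so there is $z\in V\setminus X_N(g)$ with dense orbit. Choose $U\subseteq V$ so small that $\widehat U$ misses a neighborhood $\mathcal O$ of the orbit of $p$, and take $U'$ open.

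There are $x_*\in W^u_\loc(p)$ and $y_*\in W^s_\loc(p)$, as close to $p$ as we wish, and integers $m,m'$, such that $g^m(x_*)\in U'$ and $y_*$ is interior to $g^{m'}(U')$. By the Hartman--Grobman theorem, for every large $j$ there is an orbit segment of length $j\pi$, contained in $\mathcal O$, from a point $y\in g^{m'}(U')$ near $y_*$ to a point $x\in g^{-m}(U')$ near $x_*$. The empirical measures of these segments converge to the measure on the orbit of $p$ as $j\to\infty$.

Theorem \ref{B} connects $x$ to $y$ through $U$, in at most $m+m'$ iterates and without changing $g$ on $\mathcal O$. We obtain a periodic orbit of a map in $\U$. It meets $V$, so it is $\eps$-dense. For large $j$, its measure belongs to $\mathcal N$.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
Let $f$ be robustly transitive, and let $E\oplus F$ be a dominated splitting with $k=\dim F$ minimal. Suppose that the theorem fails. By \S\ref{quotient}, there is an ergodic measure $\mu$ with $\int\log J\,d\mu\le0$.

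Consider any sequence $g_n\to f$ with periodic orbits $O_n$ whose measures $\mu_n$ converge to $\mu$. Along $O_n$, write $Dg_n$ in blocks with respect to $E\oplus E^\perp$. The block from $E$ to $E^\perp$ tends to zero uniformly. Replacing it by zero, we get a block triangular cocycle $\mathcal D_n$ with $\|\mathcal D_n-Dg_n\|\to0$. Its diagonal blocks $B_n$ and $A_n$ approach $Df|_E$ and $A$ uniformly. Hence
\begin{equation}\label{det}
\limsup_{n\to\infty}\int\log|\det A_n|\,d\mu_n\le0.
\end{equation}
We also claim that, for large $n$,
\begin{equation}\label{radius}
\text{the product of the $B_n$ along $O_n$ has spectral radius less than one.}
\end{equation}
Indeed, $\|Df^\ell|_E\|\le\frac12|\det(Df^\ell|_F)|^{1/k}$. So for small $\eta>0$, the continuous function $\log(\eta+\|Df^\ell|_E\|)$ has negative integral for $\mu$. Therefore $\int\log\|B_n^\ell\|\,d\mu_n<0$ for large $n$, where $B_n^\ell$ is the product of $\ell$ consecutive blocks. Submultiplicativity of the norm gives \eqref{radius}.

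\medskip
\noindent\emph{First step: the orbits $O_n$ can be taken $1/n$-dense.} Start with the sequence given by Theorem \ref{C}. By \eqref{det}, we can multiply $\mathcal D_n$ by scalars tending to $1$ so that its product along $O_n$ has an eigenvalue of modulus less than one. After an arbitrarily small further change, this product is invertible and hyperbolic. Franks' Lemma realizes these cocycles by maps converging to $f$. Applying Proposition \ref{spread} in small neighborhoods of these maps, we get a new sequence $g_n\to f$ with $\mu_n\to\mu$ and $O_n$ $1/n$-dense. In particular, the periods tend to infinity.

\medskip
\noindent\emph{Second step: given $\ell'$, for large $n$ the cocycle $A_n$ has no nontrivial dominated splitting with $\ell=\ell'$.} Otherwise, along a subsequence, it has such splittings with constant dimensions. Every $\hat x\in M_f$ is a limit of full orbits of $g_n$ in $O_n$: approximate $x_{-j}$ by points of $O_n$, iterate forward, and let $j\to\infty$. Passing to the limit, the invertible cocycle $A$ has a dominated splitting along every orbit in $M_f$, with the same dimensions and the same $\ell'$. Such a splitting is unique and continuous \cite[Appendix B]{BDV}. It corresponds to a nontrivial dominated splitting $F=F'\oplus F''$ of $Df|_F$. Then $(E\oplus F')\oplus F''$ is a dominated splitting for $f$, against the minimality of $k$.

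\medskip
\noindent\emph{Third step: creating a sink.} Fix a small $\eps>0$. By the second step and the theorem of Bonatti, Gourmelon and Vivier, for large $n$ there is an $\eps$-perturbation $A_n'$ of $A_n$ whose eigenvalues at the period all have the same modulus. By \eqref{det},
\[
\int\log|\det A_n'|\,d\mu_n\le C\eps,
\]
with $C>0$ depending only on $f$. So the product of the maps $e^{-2C\eps}A_n'$ along $O_n$ has spectral radius less than one. Replace the block $A_n$ of $\mathcal D_n$ by $e^{-2C\eps}A'_n$. By \eqref{radius}, the new cocycle has spectral radius less than one at the period, and for large $n$ it is within $O(\eps)$ of $Dg_n$.

Franks' Lemma now turns $O_n$ into a sink of a map which is as close to $f$ as we wish. That map is not transitive, a contradiction. \qed

\begin{thebibliography}{LPPR}

\bibitem[ABC]{ABC} F.~Abdenur, C.~Bonatti and S.~Crovisier. Nonuniform hyperbolicity for $C^1$-generic diffeomorphisms. \emph{Israel J. Math.}, 183:1--60, 2011.

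\bibitem[BC]{BC} C.~Bonatti and S.~Crovisier. R\'ecurrence et g\'en\'ericit\'e. \emph{Invent. Math.}, 158:33--104, 2004.

\bibitem[BDP]{BDP} C.~Bonatti, L.~J. D\'iaz and E.~Pujals. A $C^1$-generic dichotomy for diffeomorphisms: weak forms of hyperbolicity or infinitely many sinks or sources. \emph{Ann. of Math.}, 158:355--418, 2003.

\bibitem[BDV]{BDV} C.~Bonatti, L.~J. D\'iaz and M.~Viana. \emph{Dynamics beyond uniform hyperbolicity}. Springer, 2005.

\bibitem[BGV]{BGV} C.~Bonatti, N.~Gourmelon and T.~Vivier. Perturbations of the derivative along periodic orbits. \emph{Ergodic Theory Dynam. Systems}, 26:1307--1337, 2006.

\bibitem[Ca]{Ca} A.~Castro. The ergodic closing lemma for nonsingular endomorphisms. arXiv:0906.2031.

\bibitem[Cr]{Cr} S.~Crovisier. Perturbation de la dynamique de diff\'eomorphismes en topologie $C^1$. \emph{Ast\'erisque}, 354, 2013. Numbering as in arXiv:0912.2896.

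\bibitem[DPU]{DPU} L.~J. D\'iaz, E.~Pujals and R.~Ures. Partial hyperbolicity and robust transitivity. \emph{Acta Math.}, 183:1--43, 1999.

\bibitem[Fr]{Fr} J.~Franks. Necessary conditions for stability of diffeomorphisms. \emph{Trans. Amer. Math. Soc.}, 158:301--308, 1971.

\bibitem[GG]{GG} M.~Golubitsky and V.~Guillemin. \emph{Stable mappings and their singularities}. Springer, 1973.

\bibitem[Ha]{Ha} S.~Hayashi. Connecting invariant manifolds and the solution of the $C^1$ stability and $\Omega$-stability conjectures for flows. \emph{Ann. of Math.}, 145:81--137, 1997.

\bibitem[LP]{LP} C.~Lizana and E.~Pujals. Robust transitivity for endomorphisms. \emph{Ergodic Theory Dynam. Systems}, 33:1082--1114, 2013.

\bibitem[LPPR]{LPPR} C.~Lizana, R.~Potrie, E.~Pujals and W.~Ranter. Robust transitivity and domination for endomorphisms displaying critical points. \emph{Ergodic Theory Dynam. Systems}, 44, 2024. arXiv:2106.03291.

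\bibitem[LR]{LR} C.~Lizana and W.~Ranter. Topological obstructions for robustly transitive endomorphisms on surfaces. \emph{Adv. Math.}, 390, 2021. arXiv:1711.02218.

\bibitem[Ma]{Ma} R.~Ma\~n\'e. An ergodic closing lemma. \emph{Ann. of Math.}, 116:503--540, 1982.

\bibitem[Mo]{Mo} K.~Moriyasu. The ergodic closing lemma for $C^1$ regular maps. \emph{Tokyo J. Math.}, 15(1), 1992.

\bibitem[Pu]{Pu} C.~Pugh. The closing lemma. \emph{Amer. J. Math.}, 89:956--1009, 1967.

\bibitem[RS]{RS} A.~Rovella and M.~Sambarino. The $C^1$ closing lemma for generic $C^1$ endomorphisms. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 27:1461--1469, 2010.

\bibitem[We]{We} L.~Wen. The $C^1$ closing lemma for non-singular endomorphisms. \emph{Ergodic Theory Dynam. Systems}, 11:393--412, 1991.

\bibitem[WX]{WX} L.~Wen and Z.~Xia. $C^1$ connecting lemmas. \emph{Trans. Amer. Math. Soc.}, 352:5213--5230, 2000.

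\end{thebibliography}

\end{document}
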